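\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\alph*)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\counterwithin*{equation}{theorem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\uD}{\mathrm{D}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cball}[2]{\mathbf{B}(#1,#2)}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hom}{Hom}

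\title{Regularity for $H$-systems by convex test functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge2$ and let $H$ be a bounded Borel function. We give a short proof that every $W^{1,n}$ weak solution of the $H$-system $-\operatorname{div}(|\uD u|^{n-2}\uD u)=(H\circ u)\,\J u$ in the unit ball of $\R^n$ has a locally H\"older continuous derivative. Kolasi\'nski recently obtained this conclusion for locally Lipschitz $H$, and H\"older continuity of $u$ for continuous $H$, when the distortion of $u$ is bounded where $|u|$ is large. His proof rests on an inequality of Michael--Simon type. Ours needs neither that inequality nor the bound on the distortion. We test the system with the gradient of a convex function, evaluated at $n$ of the $n+1$ components of $u$. On balls of small energy this turns the right-hand side into a small perturbation of the left-hand side, and hole filling applies.
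\end{abstract}

\section{Introduction}

Fix an integer $n\ge2$, let $U$ be the open unit ball of $\R^n$, and let $H:\R^{n+1}\to\R$ be a bounded Borel function. This paper concerns the interior regularity of maps $u\in W^{1,n}(U,\R^{n+1})$ which satisfy the $H$-system
\[
-\operatorname{div}\bigl(|\uD u|^{n-2}\uD u\bigr)=(H\circ u)\,\J u
\]
in the weak sense of~\ref{def:hsys}. Here $\J u$ is the cross product of $\uD_1u,\ldots,\uD_nu$.

The planar case is settled. Following results of Wente~\cite{Wen69} for constant $H$, Gr\"uter~\cite{Gru81} for conformal solutions, and Bethuel~\cite{Bet92} for Lipschitz $H$, Rivi\`ere~\cite{Riv07} showed that boundedness of $H$ alone forces continuity. His proof passes through systems with antisymmetric potentials.

For $n\ge3$ the earlier results restrict either $H$ or $u$. Mou and Yang treated constant $H$ in~\cite{MY96b} and conformal solutions in~\cite{MY96}. Wang~\cite{Wan99} assumed that $\uD H$ decays at infinity. Bounded solutions were studied by Duzaar and Fuchs~\cite{DF91} and by Fusco, Kristensen, Leone, and Verde~\cite{FKLV18}. Martino and Schikorra~\cite{MaSc24} assumed a Lorentz space bound on $\uD u$, and Mi\'skiewicz, Petraszczuk, and Strzelecki~\cite{MPS23} assumed that $u\in W^{n/2,2}$ with $n$ even. Antisymmetry by itself no longer implies continuity, as the examples in~\cite{MaSc26,Sch26} show. Whether all weak solutions are continuous is the question raised in~\cite[Problem~2.4]{SS17}.

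The work closest to ours is that of Kolasi\'nski~\cite{Kol26}. He assumes that the distortion $|\uD u|^n/|\J u|$ is bounded on the set where $|u|$ is large. He pushes the stress $|\uD u|^{n-2}\uD u\circ\uD u^*$ forward by $u$ and applies the Michael--Simon type inequality of De~Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR26}, which is proved by a heat-flow argument. A differential inequality then gives lower mass ratios, these give local boundedness, and~\cite{FKLV18} gives regularity.

We keep one idea from~\cite{MY96,Kol26}, namely to test the system with a scalar weight $\eta\ge0$ times a vector field evaluated at $u$. We choose the field so that the test gives the required estimate at once. Let $v$ consist of $n$ components of $u$. On a ball of small energy, $v$ essentially takes values in a set of small volume. Hence there is a \emph{small} field $g$, the gradient of a convex function, with $\det\uD g\ge1$ on that set. Testing with $\eta\,g(v)$ produces the integrand
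\[
\eta\,|\uD u|^{n-2}\trace\bigl(\uD v^*\circ\uD g(v)\circ\uD v\bigr)
\ \ge\ n\eta\,|\uD u|^{n-2}|\det\uD v|^{2/n}
\ \ge\ n\eta\,|\det\uD v|\,.
\]
The distortion plays no role in these inequalities. The determinants on the right are, up to sign, the components of $\J u$, so the right-hand side of the system can be absorbed. We obtain
\[
\int\eta\,|\J u|\le4\varepsilon\int|\uD u|^{n-1}|\uD\eta|
\]
with small $\varepsilon$; see~\ref{lem:jacobian}. Taking $\eta=|\psi|$ controls the right-hand side of the system against an arbitrary test map $\psi$. What remains is standard.

\begin{theorem}[cf.~\ref{thm:holder} and~\ref{thm:C1}]
If $H$ is a bounded Borel function, then every weak solution of the $H$-system is locally H\"older continuous. Moreover, it is continuously differentiable and its derivative is locally H\"older continuous.
\end{theorem}

This contains the main theorem of~\cite{Kol26}, see~\ref{cor:distortion}, and answers the question from~\cite{SS17} affirmatively. We are not aware of an earlier proof for $n\ge3$. No result of~\cite{Kol26,DGPR26,FKLV18} is used. The proof of H\"older continuity relies only on textbook real analysis, chiefly the facts listed in~\ref{mr:facts}. For the derivative we also use Uhlenbeck's estimate for $n$-harmonic maps. The origins of the individual steps are given in~\ref{mr:transport}, \ref{mr:strategy}, and~\ref{mr:decay}.

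\section{Notation and weak solutions}

\begin{miniremark}\label{mr:notation}
This section sets up the notation and lists the classical facts that we quote. Open and closed balls are written $\oball ar$ and $\cball ar$, so $U=\oball01$. Integrals are taken with respect to the Lebesgue measure $\LM^n$, and $\omega_n=\LM^n(U)$. The symbol $\bullet$ denotes the inner product. For linear maps it is $A\bullet B=\trace(A^*\circ B)$, and $|A|$ is the corresponding norm.

Let $\pi_i:\R^{n+1}\to\R^n$ delete the $i$-th coordinate. The $i$-th coordinate of $\J u$ is $\pm\det\uD(\pi_i\circ u)$. Hence
\begin{equation}\label{eq:minors}
|\J u|\le\sum_{i=1}^{n+1}|\det\uD(\pi_i\circ u)|\,,\qquad
|\det\uD(\pi_i\circ u)|\le|\uD u|^n\,.
\end{equation}
If $A,S\in\Hom(\R^n,\R^n)$ and $S$ is symmetric and non-negative, then the inequality of arithmetic and geometric means for the eigenvalues of $A^*\circ S\circ A$ reads
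\begin{equation}\label{eq:amgm}
A\bullet(S\circ A)\ge n\,(\det S)^{1/n}|\det A|^{2/n}\,.
\end{equation}
\end{miniremark}

\begin{definition}\label{def:hsys}
Let $0\le h<\infty$ and let $H:\R^{n+1}\to[-h,h]$ be a Borel function. A map $u\in W^{1,n}(U,\R^{n+1})$ is a \emph{weak solution of the $H$-system} if
\begin{equation}\label{eq:hsys}
\int_U|\uD u|^{n-2}\uD u\bullet\uD\psi=\int_U(H\circ u)\,\J u\bullet\psi
\end{equation}
for every bounded $\psi\in W^{1,n}_0(U,\R^{n+1})$.
\end{definition}

\begin{miniremark}\label{mr:facts}
We shall use the following three facts.
\begin{enumerate}
\item\label{it:lusin} \emph{Lusin approximation and the area formula}~\cite[6.6.3, 3.3.2]{EG92}. Let $B$ be an open ball, $v\in W^{1,n}(B,\R^n)$, and $\delta>0$. There is a compact set $F\subseteq B$ with $\LM^n(B\setminus F)<\delta$ on which $v$ and $\uD v$ agree with a $C^1$ map and its derivative. Consequently $v[F]$ is compact and $\LM^n(v[F])\le\int_F|\det\uD v|$.

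\item\label{it:alex} \emph{Alexandrov's theorem}~\cite[6.3, 6.4]{EG92}, \cite[Theorem~14.25]{Vil09}. The distributional Hessian of a convex function $\phi:\R^n\to\R$ is a measure with values in the non-negative symmetric maps. Let $S_\phi$ be the density of its absolutely continuous part. For almost all $y$,
\[
\grad\phi(z)=\grad\phi(y)+S_\phi(y)(z-y)+o(|z-y|)
\]
as $z\to y$ through points at which $\phi$ is differentiable.

\item\label{it:campanato} \emph{Campanato's criterion}~\cite[Chapter~III, Theorem~1.2]{Gia83}. Let $w\in L^n(U,\R^N)$, $0<\rho<1$, and $0<\beta\le1$. Suppose that $r^{-n-n\beta}\inf_c\int_{\oball ar}|w-c|^n$ is bounded for $|a|\le\rho$ and $0<r\le R$, with some $0<R\le1-\rho$. Then $w$ has a representative which is H\"older continuous with exponent $\beta$ on $\oball0\rho$.
\end{enumerate}
\end{miniremark}

\section{Convex test functions and the Jacobian of a solution}

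\begin{miniremark}\label{mr:transport}
In this section we construct the field $g$ and test the system with it. Lemma~\ref{lem:brenier} is a special case of Brenier's theorem~\cite{Bre91} combined with McCann's Jacobian equation~\cite[Theorem~4.4]{McC97}. We include its proof for completeness; the first two paragraphs are Gangbo's argument~\cite{Gan94}. Convex functions with properties like those in~\ref{lem:field} also appear in Krylov's estimates for diffusion processes~\cite[Chapter~2]{Kry80}.
\end{miniremark}

\begin{lemma}\label{lem:brenier}
Suppose $\varepsilon>0$ and $G\subseteq\R^n$ is a bounded open set with $\LM^n(G)=\omega_n\varepsilon^n$. Then there is a convex function $\phi:\R^n\to\R$ with $\Lip\phi\le\varepsilon$ and $\det S_\phi\ge1$ almost everywhere in $G$.
\end{lemma}

\begin{proof}
Let $P=\cball0\varepsilon$. For continuous $f:P\to\R$ put
\[
f^\vee(y)=\max_{p\in P}\bigl(p\bullet y-f(p)\bigr)\quad\text{for $y\in\R^n$}\,,\qquad
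I(f)=\int_Pf+\int_Gf^\vee\,.
\]
Adding a constant to $f$ does not change $I(f)$, because $\LM^n(P)=\LM^n(G)$. The function $\tilde f(p)=\sup_{y\in G}(p\bullet y-f^\vee(y))$ satisfies $\tilde f\le f$ on $P$ and $\tilde f^\vee\le f^\vee$ on $G$, so $I(\tilde f)\le I(f)$. Also $\Lip\tilde f\le\sup_{y\in G}|y|$. By the Arzel\`a--Ascoli theorem, $I$ therefore has a minimiser $f$. The function $\phi=f^\vee$ is convex and $\Lip\phi\le\varepsilon$.

Suppose $\phi$ is differentiable at $y$. Every point $p$ realising the maximum in $f^\vee(y)$ is a subgradient of $\phi$ at $y$, so $p=\grad\phi(y)$. Let $\zeta:P\to\R$ be continuous, let $t>0$, and let $p_t$ realise the maximum in $(f+t\zeta)^\vee(y)$. Then
\[
-\zeta(\grad\phi(y))\le t^{-1}\bigl((f+t\zeta)^\vee(y)-\phi(y)\bigr)\le-\zeta(p_t)\,,
\]
and $p_t\to\grad\phi(y)$ as $t\downarrow0$, by compactness and the uniqueness of $p$. Minimality of $f$ and dominated convergence give $\int_G\zeta\circ\grad\phi\le\int_P\zeta$. The same holds for $-\zeta$. Thus $\grad\phi$ carries Lebesgue measure on $G$ to Lebesgue measure on $P$.

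Let $y\in G$ be a point at which the expansion in~\ref{mr:facts}\ref{it:alex} holds. For $\delta>0$ let $Q_\delta$ be the closed $\delta$-neighbourhood of $S_\phi(y)[\cball01]$. If $r$ is small, then $\cball yr\subseteq G$ and $\grad\phi$ maps almost all of this ball into $\grad\phi(y)+rQ_\delta$. Hence $\omega_n\le\LM^n(Q_\delta)$. Letting $\delta\downarrow0$ gives $\omega_n\le\omega_n\det S_\phi(y)$.
\end{proof}

\begin{lemma}\label{lem:field}
Suppose $\varepsilon>0$ and $K\subseteq\R^n$ is compact with $\LM^n(K)<\omega_n\varepsilon^n$. Then there is a smooth map $g:\R^n\to\R^n$ with bounded derivative such that $|g|\le\varepsilon$ and, for all $A\in\Hom(\R^n,\R^n)$,
\[
A\bullet(\uD g(y)\circ A)\ge
\begin{cases}
n\,|\det A|^{2/n}&\text{if $y\in K$}\,,\\
0&\text{otherwise}\,.
\end{cases}
\]
\end{lemma}

\begin{proof}
Choose a bounded open set $G\supseteq K$ of measure $\omega_n\varepsilon^n$ and take $\phi$ from~\ref{lem:brenier}. Let $\chi\ge0$ be a mollifier whose support is so small that $\int_G\chi(y-z)\ud z=1$ for $y\in K$. Put $g=\chi*\grad\phi$. Then $g$ is smooth, $|g|\le\varepsilon$, and $\uD g$ is bounded. The singular part of the Hessian of $\phi$ is non-negative, so $\uD g\ge\chi*S_\phi$ as quadratic forms. By~\ref{mr:notation}\eqref{eq:amgm},
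\[
A\bullet(\uD g(y)\circ A)\ge\int\chi(y-z)\,A\bullet(S_\phi(z)\circ A)\ud z
\ge n\,|\det A|^{2/n}\int_G\chi(y-z)\ud z\,.\qedhere
\]
\end{proof}

\begin{miniremark}\label{mr:strategy}
The next lemma is the heart of the paper. Pairing a non-negative symmetric tensor with the derivative of Brenier's map is the method of Serre~\cite{Ser18}; it extends the transport proofs of the isoperimetric and Sobolev inequalities, see~\cite{CNV04}. In effect we apply Serre's method to a projection of the stress considered in~\cite{Kol26}, without forming the push-forward. Projections onto $n$-planes were used for inequalities of Michael--Simon type by Castillon~\cite{Cas10}, together with optimal transport, and in the anisotropic case by De~Philippis and Pigati~\cite{DP26}, following Almgren, and by Firester and Tsiamis~\cite{FT26}.
\end{miniremark}

\begin{lemma}\label{lem:jacobian}
Suppose $h$ and $u$ are as in~\ref{def:hsys}, $B\subseteq U$ is an open ball, $\varepsilon>0$, $4h\varepsilon\le1$, and $\int_B|\uD u|^n<\omega_n\varepsilon^n$. Then
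\[
\int_B\eta\,|\J u|\le4\varepsilon\int_B|\uD u|^{n-1}|\uD\eta|
\]
for every Lipschitz function $\eta\ge0$ with compact support in $B$.
\end{lemma}

\begin{proof}
Fix $i$, and put $v=\pi_i\circ u$. Given $\delta>0$, take $F\subseteq B$ from~\ref{mr:facts}\ref{it:lusin}. By~\ref{mr:notation}\eqref{eq:minors}, the compact set $K=v[F]$ satisfies
\[
\LM^n(K)\le\int_F|\det\uD v|\le\int_B|\uD u|^n<\omega_n\varepsilon^n\,.
\]
Let $g$ be the map which~\ref{lem:field} associates with $K$, and put $\psi=\eta\,\pi_i^*(g(v))$. Then $\psi\in W^{1,n}_0(U,\R^{n+1})$, $|\psi|\le\varepsilon\eta$, and by the chain rule
\[
\uD u\bullet\uD\psi=\eta\,\uD v\bullet(\uD g(v)\circ\uD v)+g(v)\bullet\uD v(\grad\eta)\,.
\]
Hence~\ref{def:hsys}\eqref{eq:hsys} gives
\begin{equation}\label{eq:test}
\int_B\eta\,|\uD u|^{n-2}\,\uD v\bullet(\uD g(v)\circ\uD v)
\le\varepsilon h\int_B\eta\,|\J u|+\varepsilon\int_B|\uD u|^{n-1}|\uD\eta|\,.
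\end{equation}
The integrand on the left is non-negative. On $F$ we have $v\in K$, so there it is at least
\[
n\eta\,|\uD u|^{n-2}|\det\uD v|^{2/n}\ge n\eta\,|\det\uD v|\,,
\]
by~\ref{lem:field} and~\ref{mr:notation}\eqref{eq:minors}. The right-hand side of~\eqref{eq:test} does not depend on $F$. Letting $\delta\downarrow0$, we see that it is at least $n\int_B\eta\,|\det\uD v|$. We sum over $i$ and use~\ref{mr:notation}\eqref{eq:minors} and $n+1\le2n$ to obtain
\[
\int_B\eta\,|\J u|\le2\varepsilon h\int_B\eta\,|\J u|+2\varepsilon\int_B|\uD u|^{n-1}|\uD\eta|\,.
\]
All integrals are finite and $2\varepsilon h\le1/2$, so the conclusion follows.
\end{proof}

\begin{corollary}\label{cor:almost}
Suppose $h$ and $u$ are as in~\ref{def:hsys}, $\Lambda=4h\,\omega_n^{-1/n}$, $B\subseteq U$ is an open ball, $E=\int_B|\uD u|^n$, and $\Lambda E^{1/n}\le1/2$. Then
\[
\Bigl|\int_B|\uD u|^{n-2}\uD u\bullet\uD\psi\Bigr|\le\Lambda E^{1/n}\int_B|\uD u|^{n-1}|\uD\psi|
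\quad\text{for $\psi\in W^{1,n}_0(B,\R^{n+1})$}\,.
\]
\end{corollary}

\begin{proof}
Both sides are continuous in $\psi\in W^{1,n}$, so we may assume that $\psi$ is smooth with compact support in $B$. By~\ref{def:hsys}\eqref{eq:hsys}, the left-hand side is at most $h\int_B|\psi|\,|\J u|$. Apply~\ref{lem:jacobian} with $\eta=|\psi|$, note that $|\uD\eta|\le|\uD\psi|$ almost everywhere, and let $\varepsilon\downarrow(E/\omega_n)^{1/n}$.
\end{proof}

\section{Energy decay and regularity}

\begin{miniremark}\label{mr:decay}
It remains to deduce regularity from~\ref{cor:almost}. We use two standard devices: Widman's hole filling~\cite{Wid71} in~\ref{thm:holder}, and comparison with $n$-harmonic maps, as for instance in~\cite{HL87}, in~\ref{thm:C1}.

Throughout, $h$, $u$, and $\Lambda$ are as in~\ref{cor:almost}, and $E(a,r)=\int_{\oball ar}|\uD u|^n$. Given $0<\rho<1$, absolute continuity of the integral shows that $\sup_{|a|\le\rho}E(a,R)\to0$ as $R\downarrow0$. We fix $0<R\le1-\rho$ with $\Lambda E(a,R)^{1/n}\le1/2$ for $|a|\le\rho$. Then~\ref{cor:almost} applies to all balls $\oball ar$ with $|a|\le\rho$ and $r\le R$.
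\end{miniremark}

\begin{theorem}\label{thm:holder}
There is $0<\beta<1$, depending only on $n$, such that every weak solution of the $H$-system has a representative which is locally H\"older continuous with exponent $\beta$.
\end{theorem}

\begin{proof}
Let $\rho$ and $R$ be as in~\ref{mr:decay}, $|a|\le\rho$, and $0<2r\le R$. Let $c$ be the mean value of $u$ on the annulus $T=\oball a{2r}\setminus\cball ar$, and put $\zeta(x)=\min\{1,\max\{0,2-|x-a|/r\}\}$. Applying~\ref{cor:almost} on $\oball a{2r}$ with $\psi=\zeta\,(u-c)$ gives
\[
\int\zeta\,|\uD u|^n\le\frac12\int\zeta\,|\uD u|^n+\frac3{2r}\int_T|\uD u|^{n-1}|u-c|\,.
\]
By H\"older's inequality and Poincar\'e's inequality on $T$,
\[
E(a,r)\le C\int_T|\uD u|^n=C\bigl(E(a,2r)-E(a,r)\bigr)\,,
\]
where $C\ge1$ depends only on $n$. Define $\beta$ by $2^{-n\beta}=C/(C+1)$. Then $E(a,r)\le2^{-n\beta}E(a,2r)$, and iteration gives $E(a,r)\le(2r/R)^{n\beta}\int_U|\uD u|^n$ for $0<r\le R$. Poincar\'e's inequality on $\oball ar$ and~\ref{mr:facts}\ref{it:campanato} complete the proof, since $\rho$ is arbitrary.
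\end{proof}

\begin{miniremark}\label{mr:uhlenbeck}
We recall Uhlenbeck's interior estimate~\cite{Uhl77}; see also~\cite{GM86}. There are $0<\gamma<1$ and $C<\infty$, depending only on $n$, with the following property. If $w\in W^{1,n}(\oball ar,\R^{n+1})$ solves $\operatorname{div}(|\uD w|^{n-2}\uD w)=0$ weakly, then $w$ is continuously differentiable and
\[
|\uD w(a)|+\Bigl(\frac r{|x-a|}\Bigr)^{\gamma}|\uD w(x)-\uD w(a)|
\le C\Bigl(r^{-n}\int_{\oball ar}|\uD w|^n\Bigr)^{1/n}
\quad\text{for $0<|x-a|\le r/2$}\,.
\]
\end{miniremark}

\begin{theorem}\label{thm:C1}
Every weak solution of the $H$-system has a continuously differentiable representative whose derivative is locally H\"older continuous with exponent $\alpha=\gamma/(4n+2)$.
\end{theorem}

\begin{proof}
Let $\rho$ and $R$ be as in~\ref{mr:decay}, $|a|\le\rho$, $0<r\le R$, and $B=\oball ar$. Abbreviate $E(r)=E(a,r)$. Let $w$ minimise $\int_B|\uD w|^n$ in $u+W^{1,n}_0(B,\R^{n+1})$. Then $w$ solves the system in~\ref{mr:uhlenbeck} and $\int_B|\uD w|^n\le E(r)$. The elementary monotonicity inequality for $X\mapsto|X|^{n-2}X$, the system for $w$, and~\ref{cor:almost} with $\psi=u-w$ give
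\begin{align*}
2^{2-n}\int_B|\uD u-\uD w|^n
&\le\int_B\bigl(|\uD u|^{n-2}\uD u-|\uD w|^{n-2}\uD w\bigr)\bullet(\uD u-\uD w)\\
&\le\Lambda E(r)\Bigl(\int_B|\uD u-\uD w|^n\Bigr)^{1/n}\,.
\end{align*}
Thus $\int_B|\uD u-\uD w|^n\le(2^{n-2}\Lambda E(r))^{n/(n-1)}$. Combining this with~\ref{mr:uhlenbeck}, we obtain, for $0<s\le r/2$,
\begin{align}
E(s)&\le C\bigl((s/r)^nE(r)+E(r)^{n/(n-1)}\bigr)\,,\label{eq:energy}\\
\inf_Z\int_{\oball as}|\uD u-Z|^n&\le C\bigl((s/r)^{n+n\gamma}E(r)+E(r)^{n/(n-1)}\bigr)\,,\label{eq:excess}
\end{align}
where $C$ depends only on $n$ and $h$. For~\eqref{eq:excess} take $Z=\uD w(a)$.

Put $\sigma=\gamma/4$ and choose $0<\tau\le1/2$ with $2C\tau^\sigma\le1$. Decrease $R$ so that $E(a,R)^{1/(n-1)}\le\tau^n$ for all $|a|\le\rho$. Then~\eqref{eq:energy} gives $E(\tau r)\le\tau^{n-\sigma}E(r)$ for $r\le R$. By iteration, $E(r)\le Mr^{n-\sigma}$ for $r\le R$, with $M$ independent of $a$ and $r$.

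Finally, for $r\le\min\{R,4^{-n}\}$ take $s=r^{1+1/(2n)}$ in~\eqref{eq:excess}, so that $s\le r/2$ and $(s/r)^n=r^{1/2}$. Since $n(1-\sigma)/(n-1)\ge3/4$ and $\sigma\le1/4$, we get
\[
s^{-n}\inf_Z\int_{\oball as}|\uD u-Z|^n
\le M'\bigl(r^{\gamma/2-\sigma}+r^{n(1-\sigma)/(n-1)-1/2}\bigr)
\le2M'r^\sigma=2M's^{n\alpha}\,,
\]
with $M'$ independent of $a$ and $s$. This holds for all small $s$, so~\ref{mr:facts}\ref{it:campanato} applies to $\uD u$.
\end{proof}

\begin{corollary}[{\cite[1.1, 4.7, 4.8]{Kol26}}]\label{cor:distortion}
Let $H$ and $u$ be as in~\ref{def:hsys}. Suppose there are $\kappa,R_0<\infty$ such that $|\uD u|^n\le\kappa|\J u|$ almost everywhere on $\{|u|>R_0\}$. Then $u$ is locally bounded. It is locally H\"older continuous if $H$ is continuous, and it has a locally H\"older continuous derivative if $H$ is locally Lipschitz.
\end{corollary}

\begin{proof}
By~\ref{thm:holder} and~\ref{thm:C1}, these conclusions hold for every weak solution.
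\end{proof}

\begin{remark}
The system entered only through the inequality
\[
\Bigl|\int_U|\uD u|^{n-2}\uD u\bullet\uD\psi\Bigr|\le h\int_U|\J u|\,|\psi|\,.
\]
In particular, $H$ may also depend on $x$. It is essential that the right-hand side involves the area element $|\J u|$ and not merely $|\uD u|^n$, because area is what~\ref{lem:jacobian} controls. For this reason the argument does not apply to the systems of~\cite{MaSc26,Sch26}, nor to weakly $n$-harmonic maps into general manifolds.
\end{remark}

\subsection*{Disclosure of tools}

This paper was written by Claude, an AI model. The proofs use no machine computation.

{\small
\begin{thebibliography}{DGPR26}

\bibitem[Bet92]{Bet92} F.~Bethuel, Un r\'esultat de r\'egularit\'e pour les solutions de l'\'equation des surfaces \`a courbure moyenne prescrite, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 314 (1992).

\bibitem[Bre91]{Bre91} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991).

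\bibitem[Cas10]{Cas10} P.~Castillon, Submanifolds, isoperimetric inequalities and optimal transportation, \emph{J. Funct. Anal.} 259 (2010).

\bibitem[CNV04]{CNV04} D.~Cordero-Erausquin, B.~Nazaret, C.~Villani, A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities, \emph{Adv. Math.} 182 (2004).

\bibitem[DF91]{DF91} F.~Duzaar, M.~Fuchs, Einige Bemerkungen \"uber die Regularit\"at von station\"aren Punkten gewisser geometrischer Variationsintegrale, \emph{Math. Nachr.} 152 (1991).

\bibitem[DGPR26]{DGPR26} G.~De~Philippis, L.~Gennaioli, A.~Pigati, F.~Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.

\bibitem[DP26]{DP26} G.~De~Philippis, A.~Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv:2601.10647.

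\bibitem[EG92]{EG92} L.~C.~Evans, R.~F.~Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[FKLV18]{FKLV18} N.~Fusco, J.~Kristensen, C.~Leone, A.~Verde, On the $H$-systems in higher dimension, Report OxPDE-18/04, University of Oxford, 2018.

\bibitem[FT26]{FT26} B.~Firester, R.~Tsiamis, The anisotropic Michael--Simon inequality, arXiv:2608.31164.

\bibitem[Gan94]{Gan94} W.~Gangbo, An elementary proof of the polar factorization of vector-valued functions, \emph{Arch. Rational Mech. Anal.} 128 (1994).

\bibitem[Gia83]{Gia83} M.~Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem[GM86]{GM86} M.~Giaquinta, G.~Modica, Remarks on the regularity of the minimizers of certain degenerate functionals, \emph{Manuscripta Math.} 57 (1986).

\bibitem[Gr\"u81]{Gru81} M.~Gr\"uter, Regularity of weak $H$-surfaces, \emph{J. Reine Angew. Math.} 329 (1981).

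\bibitem[HL87]{HL87} R.~Hardt, F.-H.~Lin, Mappings minimizing the $L^p$ norm of the gradient, \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem[Kol26]{Kol26} S.~Kolasi\'nski, Regularity for $H$-systems of bounded distortion, arXiv:2610.06441.

\bibitem[Kry80]{Kry80} N.~V.~Krylov, \emph{Controlled diffusion processes}, Springer, 1980.

\bibitem[MaSc24]{MaSc24} D.~Martino, A.~Schikorra, Regularizing properties of $n$-Laplace systems with antisymmetric potentials in Lorentz spaces, \emph{Math. Ann.} (2024).

\bibitem[MaSc26]{MaSc26} D.~Martino, A.~Schikorra, Non-regularizing properties of $n$-Laplace systems with antisymmetric potentials in critical Lebesgue spaces, arXiv:2608.23105.

\bibitem[McC97]{McC97} R.~J.~McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997).

\bibitem[MPS23]{MPS23} M.~Mi\'skiewicz, B.~Petraszczuk, P.~Strzelecki, Regularity for solutions of $H$-systems and $n$-harmonic maps with $n/2$ square integrable derivatives, \emph{Nonlinear Anal.} 232 (2023).

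\bibitem[MY96a]{MY96} L.~Mou, P.~Yang, Multiple solutions and regularity of $H$-systems, \emph{Indiana Univ. Math. J.} 45 (1996).

\bibitem[MY96b]{MY96b} L.~Mou, P.~Yang, Regularity for $n$-harmonic maps, \emph{J. Geom. Anal.} 6 (1996).

\bibitem[Riv07]{Riv07} T.~Rivi\`ere, Conservation laws for conformally invariant variational problems, \emph{Invent. Math.} 168 (2007).

\bibitem[Sch26]{Sch26} D.~Schlagenhauf, A discontinuous solution of the critical $n$-Laplace system with antisymmetric potential, arXiv:2608.24393.

\bibitem[Ser18]{Ser18} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem[SS17]{SS17} A.~Schikorra, P.~Strzelecki, Invitation to $H$-systems in higher dimensions: known results, new facts, and related open problems, \emph{EMS Surv. Math. Sci.} 4 (2017).

\bibitem[Uhl77]{Uhl77} K.~Uhlenbeck, Regularity for a class of non-linear elliptic systems, \emph{Acta Math.} 138 (1977).

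\bibitem[Vil09]{Vil09} C.~Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\bibitem[Wan99]{Wan99} C.~Wang, Regularity of high-dimensional $H$-systems, \emph{Nonlinear Anal.} 38 (1999).

\bibitem[Wen69]{Wen69} H.~C.~Wente, An existence theorem for surfaces of constant mean curvature, \emph{J. Math. Anal. Appl.} 26 (1969).

\bibitem[Wid71]{Wid71} K.-O.~Widman, H\"older continuity of solutions of elliptic systems, \emph{Manuscripta Math.} 5 (1971).

\end{thebibliography}
}

\end{document}
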